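\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\jx}{\langle x\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Schr\"odinger maps on asymptotically Euclidean manifolds]
{Schr\"odinger maps on asymptotically Euclidean manifolds: global well-posedness at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

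\begin{abstract}
Let $g$ be a non-trapping, asymptotically Euclidean metric on $\R^d$, and let $(N,J)$ be a compact almost Hermitian manifold. We show that the equation
\begin{equation*}
\partial_tu=J(u)\tau_g(u),\qquad u:\R\times\R^d\to N,
\end{equation*}
is globally well-posed, with scattering, for data close to a constant in the critical Sobolev space $H^{d/2}$. The result holds for K\"ahler targets if $d\geq3$, and for all targets if $d\geq4$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The subject of this paper is the Cauchy problem for Schr\"odinger maps on a curved space,
\begin{equation}\label{SM}
\begin{cases}
\partial_tu=J(u)\tau_g(u)\quad\text{on }\R\times\R^d;\\
u(0)=u_0.
\end{cases}
\end{equation}
Here $u$ takes values in a compact Riemannian manifold $N$ with an orthogonal almost complex structure $J$, and $\tau_g(u)$ is the tension field of $u(t):(\R^d,g)\to N$. We assume that $g$ is a smooth Riemannian metric and that, for some $\delta\in(0,1)$ and all $\alpha$,
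\begin{equation}\label{AE}
|\partial^\alpha(g_{jk}(x)-\delta_{jk})|\leq C_\alpha\jx^{-\delta-|\alpha|}.
\end{equation}
We also assume that $g$ is \emph{non-trapping}: for each $R$, the geodesic segments contained in $\{|x|\leq R\}$ have bounded length. The metric need not be close to the Euclidean one. If $N=\mathbb S^2$, then \eqref{SM} is the Landau--Lifshitz equation $\partial_tu=u\times\Delta_gu$. Targets which are not K\"ahler include $\mathbb S^6$, with the cross product of $\R^7$, and general compact symplectic manifolds with compatible metrics, for which the flow was introduced in \cite{DW1}.

Fix an isometric embedding $N\subseteq\R^{n_0}$ and a point $Q\in N$. For $s\in[0,\infty]$ let
\begin{equation*}
H^s_Q=\{f:\R^d\to\R^{n_0}:f(x)\in N\text{ a.e. and }f-Q\in H^s\},
\end{equation*}
with the topology of $H^s$. The exponent $s=d/2$ is critical for scaling. We write $C_b$ for bounded continuous functions, with the uniform topology.

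\begin{theorem}\label{main1}
Suppose that $N$ is K\"ahler and $d\geq3$, or that $N$ is arbitrary and $d\geq4$. Given $\sigma\geq d/2$, there are $\epsilon_0,C>0$ for which the following statements hold on the set $\mathcal B=\{u_0\in H_Q^{d/2}:\|u_0-Q\|_{H^{d/2}}<\epsilon_0\}$.

(a) If $u_0\in\mathcal B\cap H^\infty_Q$, then \eqref{SM} has exactly one solution $u=\mathbf S(u_0)$ in $C(\R:H^\infty_Q)$.

(b) The map $\mathbf S$ has a unique continuous extension $\mathcal B\to C_b(\R:H^{d/2}_Q)$. Its values solve \eqref{SM} in the sense of distributions, and
\begin{equation}\label{lip}
\sup_{t\in\R}\|\mathbf S(u_0)(t)-\mathbf S(u_0')(t)\|_{L^2}\leq C\|u_0-u_0'\|_{L^2}.
\end{equation}
For $s\in[d/2,\sigma]$, $\mathbf S$ is continuous from $\mathcal B\cap H^s_Q$ to $C_b(\R:H^s_Q)$, and
\begin{equation}\label{Hs}
\sup_{t\in\R}\|\mathbf S(u_0)(t)-Q\|_{H^s}\leq C\|u_0-Q\|_{H^s}.
\end{equation}

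(c) For every $u_0\in\mathcal B$ there are $\phi_\pm\in H^{d/2}(\R^d:T_QN)$ such that
\begin{equation*}
\lim_{t\to\pm\infty}\|\mathbf S(u_0)(t)-Q-e^{tJ(Q)\Delta_g}\phi_\pm\|_{H^{d/2}}=0.
\end{equation*}
\end{theorem}

We know of no earlier result at the critical regularity for Schr\"odinger maps on a curved space of dimension $d\geq3$. For targets which are not K\"ahler, Theorem \ref{main1} seems to be new also when $g$ is Euclidean. In the Euclidean case, scaling shows that part (a) needs only the smallness of $\|u_0-Q\|_{\dot H^{d/2}}$. For wave maps on curved backgrounds, see Lawrie \cite{La} and Gavrus--Jao--Tataru \cite{GJT}.

On Euclidean space, with K\"ahler targets, the small data problem is well understood. Smooth local solutions were constructed in \cite{SSB}, \cite{DW2}, \cite{Mc}. For $N=\mathbb S^2$ and $d\geq3$, global well-posedness in critical Besov spaces is due to Ionescu--Kenig \cite{IK} and Bejenaru \cite{Be}. Critical Sobolev spaces were reached by Bejenaru--Ionescu--Kenig \cite{BIK} for $d\geq4$, and by Bejenaru--Ionescu--Kenig--Tataru \cite{BIKT} for $d\geq2$. Li \cite{Li1}, \cite{Li2} extended this theory to compact K\"ahler targets; see also \cite{DM}. On curved domains, the closest work concerns the stability of harmonic maps on the hyperbolic plane, at regularity above scaling \cite{LLOS}. Without the K\"ahler condition the usual energy estimate loses a derivative. Chihara \cite{Ch} overcame this loss and proved local existence on closed manifolds, in $H^{2k}$ with $2k>d/2+5$.

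We deduce Theorem \ref{main1} from a statement about curves of smooth solutions. Let
\begin{equation*}
p=\frac{2(d+2)}d,\qquad X=L^\infty_tL^2_x\cap L^p_{t,x},\qquad\|f\|_{X^s}=\|(1-\Delta)^{s/2}f\|_X.
\end{equation*}

\begin{theorem}\label{main2}
Let $d$, $g$, $N$ be as in Theorem \ref{main1}, and let $M\geq2d$ be an even integer. There are $\epsilon_1,C>0$ with the following property. Let $h\mapsto u_0^h$, $h\geq0$, be a smooth curve in $H^\infty_Q$ such that $u_0^0\equiv Q$ and
\begin{equation}\label{data}
\|\partial_hu_0^h\|_{H^j}\leq2^{(j-d/2)h}\gamma(h)\quad\text{for }0\leq j\leq M+2d,
\end{equation}
where $\epsilon:=\|\gamma\|_{L^2}+\sup\gamma\leq\epsilon_1$.

(a) The solutions $u^h$ of \eqref{SM} with data $u_0^h$ are global, and
\begin{equation}\label{curve}
\|\partial_hu^h\|_{X^j}\leq C2^{(j-d/2)h}\gamma(h)\quad\text{for }0\leq j\leq M.
\end{equation}

(b) If $\zeta$ is an $H^\infty$ solution of the equation linearized at one of the maps $u^h$, then $\|\zeta\|_X\leq C\|\zeta(0)\|_{L^2}$.
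\end{theorem}

The derivatives $\partial_hu^h$ serve as the dyadic pieces of the solution. They solve the linearized equation, so we need dispersive estimates only for that equation, and only in $L^2$. Higher derivatives are recovered by differentiating in time, which commutes with $\Delta_g$. Curves of regularized solutions were used for wave maps by Tataru \cite{Ta1}. We also use the curve to choose a gauge, by parallel transport in $h$. This is modeled on Tao's caloric gauge \cite{Tao}, with the curve of solutions in place of the heat flow.

In this gauge the linearized equation has two first order terms, $A\cdot\nabla\phi$ and $B\cdot\nabla\overline\phi$. We estimate the first by integrating over hyperplanes transversal to the frequency of $\phi$, as in the lateral spaces of \cite{IK} and \cite{BIKT}. Those papers combine a local smoothing estimate with a maximal function estimate for the flat propagator. We use instead a weighted norm $\KK$, controlled by an interaction functional that needs only the local conservation of mass. Such functionals were used by Planchon--Vega \cite{PV}, by Smith \cite{Sm} for Schr\"odinger maps, and by Ifrim--Tataru \cite{IT}; our version is close to the div-curl lemma in \cite{HTZ}. The second term, which vanishes for K\"ahler targets, is removed by a dyadic version of Chihara's transformation \cite{Ch}. The non-trapping condition enters only through the linear estimates of Marzuola--Metcalfe--Tataru \cite{MMT}.

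For targets which are not K\"ahler we need $\nabla^2u\in L^{(d+2)/2}_{t,x}$, and Strichartz estimates give this only when $d\geq4$. We leave open the case of such targets in dimension three, and the question whether smallness in $\dot H^{d/2}$ suffices when $g$ is curved.

Section \ref{notation} contains notation, some calculus lemmas, and the local theory. In section \ref{proof2} we prove Theorem \ref{main2}, assuming the estimates \eqref{key1}, \eqref{key2}, and \eqref{key3}. In section \ref{proof1} we deduce Theorem \ref{main1}. Sections \ref{smoothing}--\ref{linear} are devoted to these three estimates.

\section{Notation and preliminary lemmas}\label{notation}

We work on an interval $I=[0,T]$; negative times are treated by replacing $J$ with $-J$. Unless stated otherwise, implicit constants depend only on $g$, $N$, and $M$. Let $\CC=C^\infty(I:H^\infty)$. Lebesgue norms of time dependent functions are taken over $I\times\R^d$. The symbol $\nabla$ denotes the Euclidean gradient in $x$, and frequencies are always spatial. Let
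\begin{equation*}
q=\frac{d+2}2,\qquad r=d+2,\qquad\text{so that}\qquad\frac1p+\frac1r=\frac12,\qquad\frac1p+\frac1q=\frac1{p'}.
\end{equation*}

Fix a smooth radial function $\varphi_0$, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$, and let $\varphi(\xi)=\varphi_0(\xi)-\varphi_0(2\xi)$. For $k\in\Z$ let $P_{\leq k}=\varphi_0(2^{-k}D)$ and $P_k=\varphi(2^{-k}D)$. For $\nu>0$ let
\begin{equation*}
\Lambda_\nu f=\big(\nu^d\langle\nu\,\cdot\rangle^{-2d}\big)\ast|f|.
\end{equation*}
Then $(\Lambda_\nu f)^2\lesssim\Lambda_\nu(|f|^2)$. If $f$ has frequencies $\lesssim\nu$, then $|\nabla^jf|\lesssim\nu^j\Lambda_\nu f$.

With $\rho=(\det g)^{1/4}$, define
\begin{equation*}
\HH=-\rho\Delta_g\rho^{-1}=-\partial_jg^{jk}\partial_k+c,\qquad L=i\partial_t-\HH.
\end{equation*}
The function $c$ is real and $|\partial^\alpha c|\lesssim_\alpha\jx^{-2-\delta-|\alpha|}$. For vector valued $v\in\CC$ let
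\begin{equation*}
\NN(v)^2=\|v\|_X^2+\big\||v|\,|Lv|\big\|_{L^1}.
\end{equation*}
Let $\kappa\in(0,1/100)$ be the constant chosen in Lemma \ref{bil}. For $\xi\neq0$ let $\WW_\xi$ be the set of $v\in\CC$ with frequencies in the ball of center $\xi$ and radius $\kappa|\xi|$. Our main weighted norm is
\begin{equation}\label{Kdef}
\|W\|_\KK=\sup|\xi|\int_{I\times\R^d}|W(t,x+y)|\,|v(t,x)|^2\,dxdt,
\end{equation}
where the supremum is over $\xi\neq0$, $y\in\R^d$, and $v\in\WW_\xi$ with $\NN(v)\leq1$. This norm is monotone in $|W|$, and
\begin{equation}\label{KCS}
\|f_1f_2\|_\KK^2\leq\||f_1|^2\|_\KK\,\||f_2|^2\|_\KK.
\end{equation}

Let $\Pi$ be a smooth compactly supported map on $\R^{n_0}$ which agrees near $N$ with the nearest point projection. For $y\in N$ let $\pi(y)$ be the orthogonal projection onto $T_yN$, and let $\JJ(y)=J(y)\pi(y)$. The matrix $\JJ(y)$ is skew-symmetric, and \eqref{SM} reads $\partial_tu=\JJ(u)\Delta_gu$. On sections of $u^\ast TN$ we use the Levi-Civita derivatives $\DD_\alpha=\pi(u)\partial_\alpha$ and the operators
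\begin{equation*}
\bD=\rho^{-2}\DD_j\rho^2g^{jk}\DD_k,\qquad\LL=\DD_t-J\bD.
\end{equation*}
If $R$ is the curvature tensor of $N$, the linearized equation for a section $\zeta$ is
\begin{equation}\label{lin}
\LL\zeta=(\nabla^N_\zeta J)\tau_g(u)+g^{jk}JR(\zeta,\partial_ju)\partial_ku.
\end{equation}
In particular, $\zeta=\partial_tu$ solves \eqref{lin}.

Let $\PP^l_k$ denote the class of finite sums of products
\begin{equation*}
b(x,u)\,\partial_x^{\alpha_1}u\cdots\partial_x^{\alpha_{l'}}u,\qquad l'\geq l,\quad|\alpha_i|\geq1,\quad\sum|\alpha_i|\leq k,
\end{equation*}
where $b$ is bounded with all its derivatives. Set $l_0=2$ if $N$ is K\"ahler and $l_0=1$ otherwise. Our hypotheses imply $l_0d\geq4$.

\begin{lemma}\label{structure}
If $u$ is a smooth solution of \eqref{SM}, $\zeta$ solves \eqref{lin}, and $n\geq0$, then
\begin{align}
&\LL\DD_t^n\zeta=\sum_{|\beta|\leq2n}b_\beta\,\partial^\beta\zeta,&&b_\beta\in\PP^{l_0}_{2n+2-|\beta|},\label{st1}\\
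&\Delta_g^n\zeta=J^{-n}\DD_t^n\zeta+\sum_{|\beta|<2n}b'_\beta\,\partial^\beta\zeta,&&b'_\beta\in\PP^1_{2n-|\beta|},\label{st2}\\
&\Delta_g^{n+1}u=J^{-n-1}\DD_t^n\partial_tu+b'',&&b''\in\PP^2_{2n+2}.\label{st3}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{structure}]
We have $\partial_t\zeta=\JJ(u)\Delta_g\zeta+(d\JJ(u)\zeta)\Delta_gu$. Thus a time derivative preserves the form of the sums above, and raises the total order and the order in $\zeta$ by at most two. By induction, $\DD_t^n\zeta-J^n\pi\Delta_g^n\zeta$ is a sum as in \eqref{st2}. So is $(1-\pi)\Delta_g^n\zeta$, as we see by applying $\Delta_g^n$ to the identity $(1-\pi(u))\zeta=0$. This proves \eqref{st2}. The same argument, starting from $(1-\pi(u))\Delta_gu\in\PP^2_2$, proves \eqref{st3}.

For $n=0$, \eqref{st1} follows from \eqref{lin}. Moreover
\begin{equation*}
[\LL,\DD_t]=(\nabla^N_{\partial_tu}J)\bD+J[\DD_t,\bD],\qquad[\DD_t,\DD_j]=R(\partial_tu,\partial_ju).
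\end{equation*}
Hence $[\LL,\DD_t]$ has the form $\sum_{|\beta|\leq2}a_\beta\partial^\beta$ with $a_\beta\in\PP^{l_0}_{4-|\beta|}$, and \eqref{st1} follows by induction.
\end{proof}

We will use the following consequence of \eqref{st1}. If $K=2n+2$ and $U=\DD_t^n\partial_tu$, then
\begin{equation}\label{st4}
\LL U\in\PP^{l_0+1}_{K+2},\quad\text{and every factor has order at most }K.
\end{equation}

H\"older's inequality shows that $X\subseteq L^a_tL^b_x$ if $a\geq p$ and $2/a+d/b=d/2$. By Sobolev embedding,
\begin{equation}\label{emb}
\|\nabla^jf\|_{L^{(d+2)/\vartheta}}\lesssim\|f\|_{X^{j+d/2-\vartheta}},\qquad0<\vartheta\leq d/2.
\end{equation}

\begin{lemma}\label{product}
Let $K>d/2$ be an integer and suppose $\|u-Q\|_{X^{d/2}}\leq\eta\leq1$.

(a) If $b\in\PP^{l_0+1}_{K+2}$ and every factor has order at most $K$, then $\|b\|_{L^{p'}}\lesssim\eta\|u-Q\|_{X^K}$.

(b) If $b\in\PP^2_K$, then $\|b\|_X\lesssim\eta\|u-Q\|_{X^K}$.
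\end{lemma}

\begin{proof}[Proof of Lemma \ref{product}]
Let $f=u-Q$, and consider one product, with factors of orders $j_1,\ldots,j_l$. For part (a) we choose $\vartheta_i\in(0,d/2]$ such that
\begin{equation}\label{thetas}
\sum\vartheta_i=d/2+2=(d+2)/p',\qquad\sum(j_i-\vartheta_i)_+\leq K-d/2.
\end{equation}
Let $j_i'=\min(j_i,d/2)$. If $\sum j_i'\geq d/2+2$, take $\vartheta_i\leq j_i'$ and use $\sum j_i\leq K+2$. Otherwise take $\vartheta_i\in[j_i',d/2]$, which is possible since $(l-1)d\geq4$. In this case at most one $j_i$ exceeds $d/2$, because $d+l-2\geq d/2+2$. So \eqref{thetas} follows from $j_i\leq K$.

By \eqref{emb} and interpolation, the $i$-th factor is bounded in $L^{(d+2)/\vartheta_i}$ by $C\|f\|_{X^{d/2}}^{1-s_i}\|f\|_{X^K}^{s_i}$, where $s_i=(j_i-\vartheta_i)_+/(K-d/2)$. Since $\sum s_i\leq1$, part (a) follows.

For part (b) let $k=\sum j_i$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator. Splitting $f$ at a frequency $\nu$ gives
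\begin{equation*}
|\nabla^jf|\lesssim\nu^j\eta+\nu^{j-k}\mathcal M(\nabla^kf),\qquad1\leq j<k.
\end{equation*}
After optimizing in $\nu$, we find that the product is at most $C\eta^{l-1}\mathcal M(\nabla^kf)$.
\end{proof}

\begin{lemma}\label{sum}
Let $a\in[2,\infty)$, $b\in[2,\infty]$, and $0<s<n$. If $\|f_h\|_{L^b_tW^{j,a}_x}\leq2^{(j-s)h}\beta(h)$ for $j\in\{0,n\}$ and $h\geq0$, then
\begin{equation*}
\Big\|\int f_h\,dh\Big\|_{L^b_tW^{s,a}_x}\lesssim\|\beta\|_{L^2}.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{sum}]
For $k\geq1$ we have $2^{ks}\|P_kf_h\|_{L^b_tL^a_x}\lesssim2^{-\min(s,n-s)|k-h|}\beta(h)$. The same bound holds for $k=0$, with $P_{\leq0}$ in place of $P_0$. Now use Schur's test and the Littlewood--Paley inequality.
\end{proof}

We end this section with the local theory. On closed manifolds, existence and uniqueness are proved in \cite{Ch}, from which we take the $H^1$ estimate for differences.

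\begin{lemma}\label{local}
(a) For $u_0\in H^\infty_Q$, the problem \eqref{SM} has a unique maximal solution $u\in C([0,T_\ast):H^\infty_Q)$. If $k\geq3$ is odd and $\|\nabla u\|_{W^{1,\infty}_x}\leq R_0$ on $[0,t]$, then
\begin{equation}\label{energy}
\|u(t)-Q\|_{H^k}\leq C_{k,R_0}e^{C_{k,R_0}t}\|u_0-Q\|_{H^k}.
\end{equation}
If $T_\ast<\infty$, then $\|\nabla u(t)\|_{W^{1,\infty}}$ is unbounded.

(b) Let $a\mapsto u_0^a$ be a smooth curve in $H^\infty_Q$. The set of $a$ for which $u^a$ exists on $I$ is open. On this set $a\mapsto u^a-Q$ is $C^1$ with values in $\CC$, and $\partial_au^a$ solves \eqref{lin}.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{local}]
For $\nu\in[0,1]$ consider the equation $\partial_tu=(\nu+J)\tau_g(u)$. Lemma \ref{structure} holds with $\nu+J$ in place of $J$, uniformly in $\nu$. Let $k=2n+3$ and $U=\DD_t^n\partial_tu$. Using the inner products of $g$ and the skew-symmetry of $J$,
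\begin{equation*}
\frac12\frac d{dt}\|\DD U\|_{L^2_x}^2=-\nu\|\bD U\|_{L^2_x}^2+\big\langle\DD U,\DD\LL U+R(\partial_tu,du)U\big\rangle.
\end{equation*}
By \eqref{st4}, the second entry belongs to $\PP^2_{k+2}$, and its factors have orders $j_i\leq k$. Thus $\sum(j_i-2)_+\leq k-2$, and the Gagliardo--Nirenberg inequalities bound it in $L^2_x$ by $C_{k,R_0}\|u-Q\|_{H^k}$. Similarly, elements of $\PP^2_k$ are bounded in $L^2_x$ by $C_{k,R_0}\|u-Q\|_{H^{k-1}}$. Therefore \eqref{st3} and elliptic regularity show that $\|\DD U\|_{L^2_x}+\|u-Q\|_{L^2_x}$ is comparable to $\|u-Q\|_{H^k}$. Gronwall's inequality gives \eqref{energy}, uniformly in $\nu$.

For $\nu>0$ we extend the equation to a neighborhood of $N$ as
\begin{equation*}
\partial_tu=(\nu+\JJ(\Pi u))\big(\Delta_gu-g^{jk}d^2\Pi(u)(\partial_ju,\partial_ku)\big).
\end{equation*}
This system is strongly parabolic. It has a local solution in $Q+H^\infty$, which continues while a fixed high Sobolev norm is bounded and $u$ stays near $N$. The normal vector $w=u-\Pi u$ satisfies $w\cdot\partial_tw=\nu w\cdot\Delta_gw$, so $w=0$. Apply \eqref{energy} with a fixed $k>d/2+4$. Since $\|\nabla\partial_tu\|_{W^{1,\infty}}$ is controlled by $\|u-Q\|_{H^k}$, the solutions exist and are bounded in every Sobolev space for a time depending only on $\|u_0-Q\|_{H^k}$. Letting $\nu\to0$ along a subsequence gives a solution of \eqref{SM}, and also the continuation criterion.

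In the rest of the proof, constants may depend on $T$ and on high norms of the solutions. Suppose that $w$ is $\R^{n_0}$ valued and
\begin{equation*}
\partial_tw=\JJ(u)\Delta_gw+bw+G,\qquad b\in L^\infty_tW^{1,\infty}_x.
\end{equation*}
Pairing with $w-\Delta_gw$ and using the skew-symmetry of $\JJ$, we obtain
\begin{equation}\label{H1}
\|w\|_{L^\infty_tH^1}\lesssim\|w(0)\|_{H^1}+\|G\|_{L^1_tH^1}.
\end{equation}
The difference of two solutions satisfies such an equation with $G=0$, which proves uniqueness.

In part (b), interpolation between \eqref{H1} and \eqref{energy} gives $\|u^{a+s}-u^a\|_{H^k}\lesssim_k|s|^{3/4}$, as long as $\|\nabla u^{a+s}\|_{W^{1,\infty}}$ stays bounded. A continuity argument shows that $u^{a+s}$ exists on $I$ for small $s$. The quotient $w_s=(u^{a+s}-u^a)/s$ solves the linearization of $\partial_tu=\JJ(u)\Delta_gu$ at $u^a$, up to an error $O(|s|^{1/2})$ in $H^1$. By \eqref{H1}, if $|s|/2\leq|s'|\leq|s|$, then $\|w_s-w_{s'}\|_{H^1}\lesssim|s|^{1/2}$. Interpolating with the bounds $\|w_s\|_{H^k}\lesssim_k|s|^{-1}$, we get $\|w_s-w_{s'}\|_{H^k}\lesssim_k|s|^{1/4}$ for all $k$. Thus $w_s$ converges in $C(I:H^\infty)$, locally uniformly in $a$. Time derivatives are recovered from the equation.
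\end{proof}

\section{Proof of Theorem \ref{main2}}\label{proof2}

The argument rests on Lemma \ref{bil} and Proposition \ref{mainlin}. We state here the parts that we need. Fix a Schwartz function $\chi\geq0$ such that $\chi\geq1$ on the unit ball and $\widehat\chi$ is supported in the unit ball. Let $\chi_\mu=\mu^d\chi(\mu\,\cdot)$.

$\bullet$ Suppose that $\eta$ is small and that the complex matrices $A^j,B^j\in\CC$ satisfy
\begin{equation}\label{hyp}
\begin{split}
&\|A\|_\KK+\|A\|_{L^r}+\|\nabla A\|_{L^q}\leq\eta,\\
&\|B\|_{L^q_tW^{1,q}_x\cap L^r\cap L^\infty_tL^d_x}+\|\partial_tB\|_{L^q_tW^{-1,q}_x}\leq\eta.
\end{split}
\end{equation}
Suppose that $\phi\in\CC$ and
\begin{equation}\label{lineq}
L\phi=A^j\partial_j\phi+B^j\partial_j\overline\phi+f,\qquad\mathcal D:=\|\phi(0)\|_{L^2}+\|f\|_{L^{p'}}.
\end{equation}
Then, for every $\mu>0$,
\begin{align}
\|\phi\|_X&\lesssim\mathcal D,\label{key1}\\
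\|\chi_\mu\ast|\phi|^2\|_\KK&\lesssim\mu^{d-1}\mathcal D^2+\mu^{d-2}\mathcal D\|\nabla\phi\|_X.\label{key2}
\end{align}

$\bullet$ For every $w\in\CC$,
\begin{equation}\label{key3}
\||w|^2\|_\KK\leq C_T\|w\|^2_{C^1(I:H^{2d})}.
\end{equation}

Fix $T$, and suppose for the moment that $u^h$ exists on $I$ for $h\in[0,H]$. We write $\mu=2^h$ and $\zeta=\partial_hu^h$, and often omit the superscript $h$.

The connection $\widetilde\nabla=\nabla^N-\frac12J\nabla^NJ$ preserves both the metric and $J$. Let $\dim N=2n_1$. Starting from a constant unitary frame at $h=0$, define unitary frames $e^h(t,x):\C^{n_1}\to T_{u^h(t,x)}N$ by $\widetilde\nabla$-parallel transport in $h$. Since $J\nabla^NJ$ anticommutes with $J$, for $\alpha\in\{t,1,\ldots,d\}$ we have
\begin{equation*}
\DD_\alpha(e\phi)=e\big(\partial_\alpha\phi+A_\alpha\phi+B_\alpha\overline\phi\big),\qquad B_\alpha=\mathsf B(u,e)\partial_\alpha u.
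\end{equation*}
Here $A_\alpha$ is the connection matrix of $\widetilde\nabla$. The function $\mathsf B$ is smooth on the compact unitary frame bundle, and it vanishes if $N$ is K\"ahler. The $h$-component of the connection is zero, so
\begin{equation}\label{gauge}
A^h_\alpha=\int_0^hF^{h'}_\alpha\,dh',\qquad F_\alpha=e^{-1}\widetilde R(\zeta,\partial_\alpha u)e,
\end{equation}
where $\widetilde R$ is the curvature of $\widetilde\nabla$. Also, $\partial_\alpha e-eA_\alpha$ is a smooth function of $(u,e)$ times $\partial_\alpha u$. Writing $A_x=(A_1,\ldots,A_d)$, define
\begin{equation*}
\Theta(h)=\|u^h-Q\|_{X^{d/2}}+\|A_x^h\|_{\KK\cap L^q_tW^{1,q}_x\cap L^r\cap L^\infty_tL^d_x}+\|A_t^h\|_{L^q}.
\end{equation*}
Then $\Theta(0)=0$. The function $\Theta$ is continuous, by Lemma \ref{local}, \eqref{gauge}, \eqref{KCS}, and \eqref{key3}.

\begin{lemma}\label{boot}
There are $\eta,C_0>0$, independent of $T$ and $H$, with the following property. If $\epsilon\leq\eta$ and $\Theta\leq\eta$ on $[0,H]$, then the estimates of Theorem \ref{main2} hold on $I$ for $h\in[0,H]$, and $\Theta\leq C_0\epsilon$ on $[0,H]$.
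\end{lemma}

\begin{proof}[Proof of Lemma \ref{boot}]
\textbf{Step 1:} the operator $\LL$. Let $Z\in\CC$ be a section of $u^\ast TN$ and let $\phi=\rho e^{-1}Z$. Then
\begin{equation*}
\rho e^{-1}J\LL Z=L\phi+2g^{jk}\big(A_j\partial_k\phi+B_j\partial_k\overline\phi\big)+V\phi,
\end{equation*}
where $V(t,x)$ is a real linear map and
\begin{equation*}
|V|\lesssim|A_t|+|B_t|+|\nabla A_x|+|\nabla B_x|+|A_x|+|B_x|+|A_x|^2+|B_x|^2.
\end{equation*}
By \eqref{emb}, $\|\nabla u\|_{L^r\cap L^\infty_tL^d_x}\lesssim\eta$. If $\mathsf B\neq0$ then $d\geq4$, and \eqref{emb} also gives $\|\nabla u\|_{L^q_tW^{1,q}_x}+\|\partial_tu\|_{L^q}\lesssim\eta$. We have
\begin{equation*}
\begin{split}
|\nabla B_x|&\lesssim|\nabla^2u|+(|A_x|+|\nabla u|)|\nabla u|,\\
|\partial_tB_j-\partial_jB_t|&\lesssim(|A_t|+|\partial_tu|)(|A_x|+|\nabla u|).
\end{split}
\end{equation*}
The last expression is $O(\eta)$ in $L^q_tL^a_x$, where $1/a=1/q+1/d<1$, and $L^a\subseteq W^{-1,q}$. Thus \eqref{hyp} holds with $C\eta$ in place of $\eta$, and $\|V\|_{L^q}\lesssim\eta$. We apply \eqref{key1} and \eqref{key2} and absorb $V\phi$. With $\mathcal D(Z)=\|Z(0)\|_{L^2}+\|\LL Z\|_{L^{p'}}$, the result is
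\begin{equation}\label{cov}
\begin{split}
\|Z\|_X&\lesssim\mathcal D(Z),\\
\|\chi_\mu\ast|Z|^2\|_\KK&\lesssim\mu^{d-1}\mathcal D(Z)^2+\mu^{d-2}\mathcal D(Z)\|\nabla(\rho e^{-1}Z)\|_X.
\end{split}
\end{equation}
The coefficients on the right-hand side of \eqref{lin} are $O(\eta)$ in $L^q$. So \eqref{cov} gives the estimate in Theorem \ref{main2} (b).

\textbf{Step 2:} derivatives of $u$. Let $K=M+2d$ and $U=\DD_t^{K/2-1}\partial_tu$. By \eqref{data}, $\|u_0^h-Q\|_{H^K}\lesssim\eta\mu^{K-d/2}$. From \eqref{st3}, \eqref{st4}, \eqref{cov}, Lemma \ref{product}, and elliptic regularity we get
\begin{equation*}
\begin{split}
\|u-Q\|_{X^K}&\lesssim\|U\|_X+\eta+\eta\|u-Q\|_{X^K},\\
\|U\|_X&\lesssim\eta\mu^{K-d/2}+\eta\|u-Q\|_{X^K}.
\end{split}
\end{equation*}
Hence $\|u-Q\|_{X^K}\lesssim\eta\mu^{K-d/2}$. We interpolate with the bound in $X^{d/2}$ and use Bernstein's inequality and \eqref{emb}. For $1\leq j\leq M+2$ and $0<\vartheta\leq d/2$ this gives
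\begin{equation}\label{ubound}
\|\nabla^ju\|_{L^\infty}\lesssim\eta\mu^j,\qquad\|\nabla^ju\|_{L^{(d+2)/\vartheta}}\lesssim\eta\mu^{(j-\vartheta)_+}.
\end{equation}
Consequently, for $0\leq k\leq M$,
\begin{equation}\label{bbound}
\|b\|_{L^\infty}\lesssim\eta\mu^k\ \text{ if }b\in\PP^1_k,\qquad\|b\|_{L^q}\lesssim\eta\mu^k\ \text{ if }b\in\PP^{l_0}_{k+2}.
\end{equation}
For the second bound, place two factors in $L^r$ and the rest in $L^\infty$. If there is only one factor, then $d\geq4$ and we use $\vartheta=2$.

\textbf{Step 3:} derivatives of $\zeta$. Let $\Sigma=\sum_{j\leq M}\mu^{-j}\|\zeta\|_{X^j}$ and $Z_n=\DD_t^n\zeta$. By \eqref{st1}, \eqref{st2}, \eqref{data}, and \eqref{bbound},
\begin{equation}\label{DZ}
\mathcal D(Z_n)\lesssim\mu^{2n}\big(\mu^{-d/2}\gamma(h)+\eta\Sigma\big),\qquad0\leq2n\leq M.
\end{equation}
Elliptic regularity, \eqref{st2}, and \eqref{cov} now give
\begin{equation*}
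\Sigma\lesssim\|\zeta\|_X+\mu^{-M}\|\Delta_g^{M/2}\zeta\|_X\lesssim\mu^{-d/2}\gamma(h)+\eta\Sigma.
\end{equation*}
This proves \eqref{curve}. In particular, for $0\leq j\leq2$,
\begin{equation}\label{zbound}
\|\nabla^j\zeta\|_{L^\infty}+\mu\|\nabla^j\zeta\|_{L^r\cap L^\infty_tL^d_x}\lesssim\mu^j\gamma(h).
\end{equation}
From \eqref{gauge}, \eqref{ubound}, and \eqref{zbound} we obtain first $|A_x|+|\nabla e|\lesssim\mu$, and then $|\nabla A_x|+|\nabla^2e|\lesssim\mu^2$.

\textbf{Step 4:} the weighted estimate. Take $2n=M-2>d/2+1$. At a fixed time, rescale \eqref{st2} from the ball $B(x,1/\mu)$ to the unit ball. We get an elliptic system of order $2n$. Its leading coefficients are uniformly smooth since $\mu\geq1$, and its other coefficients are bounded by \eqref{bbound}. The interior estimate and Sobolev embedding give
\begin{equation*}
|\zeta|^2+\mu^{-2}|\nabla\zeta|^2\lesssim\chi_\mu\ast\big(|Z_0|^2+\mu^{-4n}|Z_n|^2\big).
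\end{equation*}
For $n'\in\{0,n\}$, \eqref{st2} and Step 3 show that $\|\nabla(\rho e^{-1}Z_{n'})\|_X\lesssim\mu^{2n'+1-d/2}\gamma(h)$. Thus, by \eqref{cov} and \eqref{DZ},
\begin{equation}\label{zK}
\big\||\zeta|^2+\mu^{-2}|\nabla\zeta|^2\big\|_\KK\lesssim\mu^{-1}\gamma(h)^2.
\end{equation}

\textbf{Step 5:} the bound on $\Theta$. We have $u^h-Q=\int_0^h\zeta^{h'}dh'$. So \eqref{curve} and Lemma \ref{sum} give $\|u^h-Q\|_{X^{d/2}}\lesssim\epsilon$. By \eqref{gauge}, \eqref{KCS}, and \eqref{zK},
\begin{equation*}
\begin{split}
\|A_x\|_\KK&\lesssim\iint_{0\leq h_2\leq h_1\leq h}\big\||\zeta^{h_1}|\,|\nabla\zeta^{h_2}|\big\|_\KK\,dh_1dh_2\\
&\lesssim\iint_{0\leq h_2\leq h_1}2^{(h_2-h_1)/2}\gamma(h_1)\gamma(h_2)\,dh_1dh_2\lesssim\epsilon^2.
\end{split}
\end{equation*}
Let $\widetilde\gamma(h)=\int_0^h2^{h'-h}\gamma(h')\,dh'$, so that $\|\widetilde\gamma\|_{L^2}\lesssim\epsilon$. Integrating \eqref{zbound} in $h$ and using the equation, we get $\|\nabla u\|_{L^\infty}+\|\partial_tu\|_{L^r}\lesssim\mu\widetilde\gamma(h)$. Therefore
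\begin{equation*}
\|F_x\|_{L^r\cap L^\infty_tL^d_x}+\|F_t\|_{L^q}\lesssim\gamma(h)\widetilde\gamma(h),
\end{equation*}
and the corresponding norms of $A_x$ and $A_t$ are $O(\epsilon^2)$. Finally, \eqref{ubound} with $\vartheta=1$, \eqref{zbound}, and the bounds on $\nabla e$ and $\nabla^2e$ give
\begin{equation*}
\|F_x\|_{L^q_tW^{j,q}_x}\lesssim\mu^{j-1}\gamma(h),\qquad0\leq j\leq2.
\end{equation*}
By Lemma \ref{sum}, $\|A_x\|_{L^q_tW^{1,q}_x}\lesssim\epsilon$.
\end{proof}

To finish the proof of Theorem \ref{main2}, let $\epsilon_1=\min(\eta,\eta/(2C_0))$. Let $H_\ast$ be the supremum of the numbers $H$ such that $u^h$ exists on $I$ and $\Theta(h)\leq\eta$ for all $h\leq H$. Then $H_\ast>0$ by Lemma \ref{local}. Suppose $H_\ast<\infty$. By \eqref{ubound}, $\|\nabla u^h\|_{W^{1,\infty}_x}$ is bounded on $I$, uniformly for $h<H_\ast$. By Lemma \ref{local} (b), the same bound holds for $u^{H_\ast}$ wherever this solution is defined in $I$. Hence $u^{H_\ast}$ exists on $I$, and so does $u^h$ for $h$ near $H_\ast$. Since $\Theta$ is continuous and $\Theta(H_\ast)\leq\eta/2$, this contradicts the definition of $H_\ast$. Thus $H_\ast=\infty$. The theorem follows because $T$ is arbitrary and the constants do not depend on it.

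\section{Proof of Theorem \ref{main1}}\label{proof1}

Fix an even integer $M\geq2d$ with $M>\sigma$. Let $\psi:[0,\infty)\to[0,1]$ be smooth, with $\psi(0)=0$ and $\psi=1$ on $[1,\infty)$. For $u_0\in\mathcal B$ define
\begin{equation}\label{reg}
v^h=Q+\psi(h)\varphi_0(2^{-h}D)(u_0-Q),\qquad u_0^h=\Pi(v^h).
\end{equation}
By Bernstein's inequality, $\|\nabla^jv^h\|_{L^\infty}\lesssim\epsilon_02^{jh}$ for $j\geq1$. If $h\leq1$, then $|v^h-Q|\lesssim\epsilon_0$. If $h\geq1$, we average $|v^h(x)-u_0(y)|$ over $|y-x|\leq2^{-h}$ and find
\begin{equation}\label{dist}
\operatorname{dist}(v^h(x),N)\lesssim2^{-h}\|\nabla v^h\|_{L^\infty}+2^{dh/2}\|v^h-u_0\|_{L^2}\lesssim\epsilon_0.
\end{equation}
So $u_0^h$ is a smooth curve in $H^\infty_Q$, and $u_0^h\to u_0$ in $L^2$. Since $\partial_hu_0^h=d\Pi(v^h)\partial_hv^h$, the hypothesis \eqref{data} holds with $\gamma(h)=C2^{dh/2}\|\partial_hv^h\|_{L^2}\lesssim\epsilon_0$. By Plancherel's theorem,
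\begin{equation*}
\int_0^\infty2^{(2s-d)h}\gamma(h)^2\,dh\lesssim\|u_0-Q\|^2_{H^s}.
\end{equation*}
For $H\geq1$, the integral over $[H,\infty)$ involves only the frequencies $|\xi|\geq2^H$ of $u_0$.

Theorem \ref{main2} and Lemma \ref{sum} show that $u^h$ converges in $C_b(\R:H^{d/2}_Q)$ as $h\to\infty$. We define $\mathbf S(u_0)=u$ to be the limit. If $u_0\in H^s_Q$ and $d/2\leq s<M$, the same argument gives \eqref{Hs} and
\begin{equation}\label{tail}
\sup_t\|u(t)-u^H(t)\|_{H^s}\lesssim\|\mathbf 1_{\{|D|\geq2^H\}}(u_0-Q)\|_{H^s},\qquad H\geq1.
\end{equation}
The convergence in $H^1$ allows us to pass to the limit in the equation, written as
\begin{equation*}
\partial_tu=\rho^{-2}\partial_j\big(\rho^2g^{jk}\JJ(u)\partial_ku\big)-g^{jk}\partial_j(\JJ(u))\partial_ku.
\end{equation*}

If $u_0\in H^\infty_Q$, take $s>d/2+2$. Then $\|\nabla u^h\|_{W^{1,\infty}_x}$ is bounded uniformly in $t$ and $h$. By \eqref{energy}, $u\in C(\R:H^\infty_Q)$. Together with the uniqueness in Lemma \ref{local}, this proves part (a).

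We turn to \eqref{lip}. Let $\ell=\|u_0-u_0'\|_{L^2}>0$, and choose $h\geq0$ so that $2^{dh/2}\ell=2\epsilon_0$. By \eqref{curve},
\begin{equation*}
\|u-u^h\|_{L^\infty_tL^2_x}+\|u'-u'^h\|_{L^\infty_tL^2_x}\lesssim\epsilon_02^{-dh/2}\lesssim\ell.
\end{equation*}
Also $\|v^h-v'^h\|_{L^\infty}\lesssim\epsilon_0$. In view of \eqref{dist}, the maps
\begin{equation*}
w_a=\Pi\big((1-a)v^h+av'^h\big),\qquad a\in[0,1],
\end{equation*}
form a smooth curve in $H^\infty_Q$ from $u_0^h$ to $u_0'^h$, and $\|\partial_aw_a\|_{L^2}\lesssim\ell$. By Moser's inequality, $\|w_a-Q\|_{H^{d/2}}\lesssim\epsilon_0$. So, after decreasing $\epsilon_0$, we may apply the construction \eqref{reg} to each $w_a$. The regularizations satisfy $\|\partial_aw_a^{h'}\|_{L^2}\lesssim\ell$. By Lemma \ref{local} (b) and Theorem \ref{main2} (b), the $a$-derivatives of the corresponding solutions are $O(\ell)$ in $X$. We integrate in $a$ and let $h'\to\infty$, to get $\|u^h-u'^h\|_{L^\infty_tL^2_x}\lesssim\ell$. This proves \eqref{lip}.

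Along a sequence of data converging in $H^s_Q$, the right-hand side of \eqref{tail} tends to zero uniformly as $H\to\infty$. For fixed $H$, the functions $u^H-Q$ are uniformly bounded in $H^M$. Thus the high frequency tails of the solutions are uniformly small in $H^s$, and \eqref{lip} implies continuity in $C_b(\R:H^s_Q)$. The extension is unique because $u_0^h\to u_0$ in $H^{d/2}$. This proves part (b).

For part (c), note that $e^{tJ(Q)\Delta_g}$ is bounded on each $H^s$, uniformly in $t$. By \eqref{tail}, it suffices to treat $u=u^h$ for a fixed $h$. Then $u-Q\in X^M$ on the whole line, so $\nabla^j(u-Q)\in L^p\cap L^\infty$ for $j\leq2$. Let $\Phi:N\to T_QN$ be smooth, with $\Phi(Q)=0$ and $d\Phi(Q)=\mathrm{Id}$. If $N$ is K\"ahler, we take $\Phi$ to be a holomorphic normal coordinate system near $Q$. The function $w=\Phi(u)$ satisfies
\begin{equation*}
\partial_tw-J(Q)\Delta_gw=\big(d\Phi\,J-J(Q)d\Phi\big)\tau_g(u)-g^{jk}J(Q)\nabla^Nd\Phi(\partial_ju,\partial_ku).
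\end{equation*}
The right-hand side is bounded by $C(\sum_{j\leq2}|\nabla^j(u-Q)|)^{l_0+1}$. It belongs to $L^{p'}$, since $(l_0+1)p'\geq p$. By Lemma \ref{free} below, $e^{-tJ(Q)\Delta_g}w(t)$ converges in $L^2$ as $t\to\pm\infty$.

The function $t\mapsto\|u(t)-Q\|_{L^p}^p$ is integrable and uniformly continuous, so it tends to zero. Since $p<4$,
\begin{equation*}
\|u(t)-Q-w(t)\|_{L^2}\lesssim\|u(t)-Q\|^2_{L^4}\to0.
\end{equation*}
This proves scattering in $L^2$. Interpolation with the uniform bound in $H^M$ gives part (c).

\section{Local smoothing and commutator estimates}\label{smoothing}

Let $m(x)=\jx^{-(1+\delta)/2}$ and
\begin{equation*}
\|\phi\|_E^2=\|\jx^{-1}\phi\|_{L^2}^2+\sum_{k\in\Z}2^k\|mP_k\phi\|_{L^2}^2.
\end{equation*}
Let $Y$ be the sum of the four spaces with norms
\begin{equation*}
\|F\|_{L^1_tL^2_x},\qquad\|F\|_{L^{p'}},\qquad\|\jx F\|_{L^2},\qquad\Big(\sum_{k\in\Z}2^{-k}\|m^{-1}P_kF\|_{L^2}^2\Big)^{1/2}.
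\end{equation*}

\begin{lemma}\label{free}
If $\phi\in\CC$ and $t_0\in\{0,T\}$, then $\|\phi\|_{X\cap E}\lesssim\|\phi(t_0)\|_{L^2}+\|L\phi\|_Y$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{free}]
The local smoothing norm of \cite{MMT} is equivalent to
\begin{equation*}
\|\phi\|_{LE}^2=\sum_{k\in\Z}2^k\sup_{R\geq\max(1,2^{-k})}R^{-1}\|P_k\phi\|^2_{L^2(I\times\{|x|\leq R\})}.
\end{equation*}
We use the following facts from \cite[Section 1, in particular Theorem 1.20]{MMT}, which build on \cite{Ta2}. They hold for $d\geq3$ and for any operator $\HH=-\partial_jg^{jk}\partial_k+c$ with real, time independent coefficients, provided that $g$ is non-trapping and satisfies \eqref{AE} and that $|c|\lesssim\jx^{-2-\delta}$. First, $\|\jx^{-1}\phi\|_{L^2}\lesssim\|\phi\|_{LE}$. Second, $\HH$ has no positive eigenvalues. Third, suppose that zero is neither an eigenvalue nor a resonance, a resonance being a nonzero solution of $\HH w=0$ with finite spatial $LE$ norm. Then
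\begin{equation}\label{MMT}
\|P_c\phi\|_{X\cap LE}\lesssim\|\phi(0)\|_{L^2}+\|L\phi\|_{L^1_tL^2_x+L^{p'}+LE^\ast},
\end{equation}
uniformly in $T$, where $P_c$ projects onto the continuous spectrum.

Suppose $\HH w=0$ and $\jx^{-1}w\in L^2$. Then $w/\rho$ is harmonic for $g$, and Caccioppoli's inequality gives
\begin{equation*}
\int_{|x|\leq R}|\nabla(w/\rho)|^2\,dx\lesssim R^{-2}\int_{R\leq|x|\leq2R}|w|^2\,dx\to0\qquad\text{as }R\to\infty.
\end{equation*}
So $w/\rho$ is constant, and hence $w=0$. Since $\HH\geq0$, it follows that \eqref{MMT} holds with $P_c=1$.

It remains to see that $\|\phi\|_E\lesssim\|\phi\|_{LE}$; duality and time reversal then give the lemma. For $k\geq0$ we sum over dyadic annuli. For $k<0$ we first use $|P_k\phi|^2\lesssim\Lambda_{2^k}(|P_k\phi|^2)$ and $\Lambda_{2^k}(m^2)\lesssim(2^{-k}+|x|)^{-1-\delta}$, and then sum over dyadic annuli.
\end{proof}

We now refine the dyadic decomposition. Write $\varphi=\sum_{\omega\in\Omega}\varphi_\omega$, where $\Omega=-\Omega$ is a finite subset of $\{1/2\leq|\omega|\leq2\}$. We take $\varphi_\omega$ smooth, real, and supported in $B(\omega,\kappa/8)\cap\operatorname{supp}\varphi$, with $\varphi_{-\omega}(\xi)=\varphi_\omega(-\xi)$. For $\theta=(k,\omega)\in\Z\times\Omega$ let
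\begin{equation*}
P_\theta=\varphi_\omega(2^{-k}D),\qquad\phi_\theta=P_\theta\phi,\qquad-\theta=(k,-\omega).
\end{equation*}
Whenever $\theta$ appears in a formula, $k$ denotes its first component.

Since $d\geq3$, the weights $m^{\pm2}$ and $\jx^{\pm2}$ belong to the Muckenhoupt class $A_2$. Littlewood--Paley theory, with and without weights, gives
\begin{equation}\label{Y1}
\sum_\theta\|P_\theta F\|_Y^2\lesssim\|F\|_Y^2.
\end{equation}
If $v$ and $F$ both have frequencies $\approx2^k$, we may localize each of the four parts of $F$ to these frequencies. H\"older's inequality then gives
\begin{equation}\label{Y2}
\big\||v|\,|F|\big\|_{L^1}\lesssim\|v\|_{X\cap E}\|F\|_Y.
\end{equation}

\begin{lemma}\label{comm}
Let $\phi\in\CC$, and let $v_\theta\in\CC$ be any functions with frequencies $\approx2^k$. Then
\begin{equation*}
\begin{split}
\sum_\theta\|[P_\theta,\HH]\phi\|_Y^2&\lesssim\|\phi\|_E^2,\\
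\sum_\theta\big\||v_\theta|\,|[P_\theta,\HH]\phi|\big\|_{L^1}&\lesssim\|\phi\|_E\Big(\sum_\theta\|v_\theta\|_E^2\Big)^{1/2}.
\end{split}
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{comm}]
Weighted Littlewood--Paley theory gives
\begin{equation*}
\sum_\theta\|\jx[P_\theta,c]\phi\|_{L^2}^2\lesssim\|\jx^{-1}\phi\|_{L^2}^2,
\end{equation*}
which suffices for the contribution of $c$. It remains to consider $C_\theta=\partial[P_\theta,a]\partial\phi$, where $a$ is one of the coefficients $g^{jk}$ and $\partial$ denotes first order derivatives. We claim that
\begin{equation*}
|a(x)-a(y)|\lesssim|x-y|\,m(x)m(y).
\end{equation*}
Indeed, suppose $|y|\leq|x|$. If $|x-y|\leq\jx/2$, use the mean value theorem. Otherwise use $|a(x)-a(y)|\lesssim\langle y\rangle^{-\delta}\leq\jx m(x)m(y)$. It follows that, for any smooth multiplier $\widetilde P_j$ localized at frequencies $\approx2^j$,
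\begin{equation}\label{c1}
\|m^{-1}[\widetilde P_j,a]f\|_{L^2}\lesssim2^{-j}\|mf\|_{L^2}.
\end{equation}

Let $f_l=\partial P_l\phi$ and $s_l=2^{l/2}\|mP_l\phi\|_{L^2}$, so that $\|mf_l\|_{L^2}\lesssim2^{l/2}s_l$. Choose $\widetilde P_l=P_{l-1}+P_l+P_{l+1}$. Then
\begin{equation}\label{c2}
\begin{aligned}
{[P_\theta,a]}f_l&=P_\theta[a,\widetilde P_l]f_l&&\text{if }l>k+5,\\
P_j[P_\theta,a]f_l&=-[P_j,a]P_\theta f_l&&\text{if }j>k+5.
\end{aligned}
\end{equation}
Moreover $P_j[P_\theta,a]f_l=0$ unless $\min(|j-k|,|l-k|)\leq5$. By \eqref{c1} and \eqref{c2},
\begin{equation*}
\|m^{-1}P_j[P_\theta,a]f_l\|_{L^2}\lesssim2^{-\max(j,k,l)}2^{l/2}s_l.
\end{equation*}
With $\widetilde s_k=\sum_l2^{-|l-k|/2}s_l$, we obtain
\begin{equation*}
2^{-j/2}\|m^{-1}P_jC_\theta\|_{L^2}\lesssim2^{-|j-k|/2}\widetilde s_k.
\end{equation*}
This proves the first estimate, since $\sum\widetilde s_k^{\,2}\lesssim\|\phi\|_E^2$.

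For $l\leq k+5$ write $\partial[P_\theta,a]f_l=[\partial P_\theta,a]f_l-(\partial a)P_\theta f_l$, and recall that $|\partial a|\lesssim m^2$. For $l>k+5$ use \eqref{c2}. Then \eqref{c1} gives
\begin{equation*}
\|m^{-1}C_\theta\|_{L^2}\lesssim\sum_l\min(1,2^{k-l})2^{l/2}s_l=2^{k/2}\widetilde s_k.
\end{equation*}
The second estimate follows, because $2^{k/2}\|mv_\theta\|_{L^2}\lesssim\|v_\theta\|_E$.
\end{proof}

\section{Bilinear estimates}\label{bilinear}

\begin{lemma}\label{bil}
The following holds if $\kappa$ is small enough, depending only on $g$. Let $v\in\WW_\xi$ with $\NN(v)\leq1$, and let $\lambda=|\xi|$. For $w\in\CC$ and $\mu>0$ put
\begin{equation*}
\mathcal I=\sup_{y\in\R^d}\lambda\int_{I\times\R^d}\Lambda_\mu(|w|^2)(t,x+y)\,|v(t,x)|^2\,dxdt.
\end{equation*}

(a) We have $\mathcal I\lesssim\lambda\mu^{d-2}\|w\|_X^2$.

(b) If $w$ has frequencies at most $\kappa\lambda$, then $\mathcal I\lesssim\mu^{d-1}\NN(w)^2$.

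(c) The estimate \eqref{key3} holds.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bil}]
The function $\Lambda_\mu(|w|^2)$ is bounded by $C\|w\|_X^2$ in $L^{p/2}$ and by $C\mu^d\|w\|_X^2$ in $L^\infty$. Its $L^q$ norm is therefore at most $C\mu^{d-2}\|w\|_X^2$. Part (a) follows, since $1/q+2/p=1$.

For part (b) let $\mathbf e=\xi/\lambda$. For $f\in\{v,w\}$ define
\begin{equation*}
\varrho_f(t,s)=\int_{x\cdot\mathbf e=s}|f|^2,\qquad j_f(t,s)=2\int_{x\cdot\mathbf e=s}\mathbf e_ag^{ab}\operatorname{Im}(\overline f\cdot\partial_bf).
\end{equation*}
Since $c$ is real,
\begin{equation*}
\partial_t\varrho_f+\partial_sj_f=2\int_{x\cdot\mathbf e=s}\operatorname{Im}(\overline f\cdot Lf).
\end{equation*}
The right-hand side is bounded in $L^1_{t,s}$ by $2\NN(f)^2$. Given $s_0\in\R$, we differentiate the quantity
\begin{equation*}
\iint_{s'<s+s_0}\varrho_v(t,s)\varrho_w(t,s')\,dsds'
\end{equation*}
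in time and integrate over $I$. This gives
\begin{equation}\label{inter}
\iint\big[j_v(t,s)\varrho_w(t,s+s_0)-\varrho_v(t,s)j_w(t,s+s_0)\big]\,dsdt\leq5\NN(w)^2.
\end{equation}

The frequency localizations imply $|\nabla v-i\xi v|\leq C\kappa\lambda\Lambda_{\kappa\lambda}v$ and $|\nabla w|\leq C\kappa\lambda\Lambda_{\kappa\lambda}w$. Therefore
\begin{equation*}
j_v\geq c_0\lambda\varrho_v-C\kappa\lambda(\varrho_v+\mathsf k\ast\varrho_v),\qquad|j_w|\leq C\kappa\lambda(\varrho_w+\mathsf k\ast\varrho_w).
\end{equation*}
Here $\mathsf k$ is a probability density on $\R$, and the constants $c_0,C>0$ do not depend on $\kappa$. The number
\begin{equation*}
\Gamma=\sup_{s_0}\iint\varrho_v(t,s)\varrho_w(t,s+s_0)\,dsdt
\end{equation*}
is finite, and \eqref{inter} gives $c_0\lambda\Gamma\leq4C\kappa\lambda\Gamma+5\NN(w)^2$. We fix $\kappa$ so that $8C\kappa\leq c_0$. Then $\lambda\Gamma\lesssim\NN(w)^2$. Part (b) follows from the pointwise bound
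\begin{equation*}
\Lambda_\mu(|w|^2)(t,x)\leq\mu^d\int_\R\langle\mu s\rangle^{-2d}\varrho_w(t,x\cdot\mathbf e-s)\,ds.
\end{equation*}

For part (c), recall that $|P_kw|^2\lesssim\Lambda_{2^k}(|P_kw|^2)$. We apply part (b) if $2^{k+1}\leq\kappa\lambda$, and part (a) otherwise. This gives
\begin{equation*}
\||P_kw|^2\|_\KK^{1/2}\lesssim2^{k(d-1)/2}\NN(P_kw)\leq C_T2^{k(d-1)/2}\|P_kw\|_{C^1(I:H^2)}.
\end{equation*}
Now sum over $k\in\Z$, using \eqref{KCS}.
\end{proof}

\section{The main linear estimate}\label{linear}

\begin{proposition}\label{mainlin}
There is $\eta_0>0$, independent of $T$, such that \eqref{hyp} and \eqref{lineq} imply \eqref{key1} and \eqref{key2} whenever $0<\eta\leq\eta_0$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{mainlin}]
Fix $k_0$ with $2^{1-k_0}\leq\kappa/8$, and write $A_{(k)}=P_{\leq k-k_0}A$ and $B_{(k)}=P_{\leq k-k_0}B$. Let $\psi_\theta=P_\theta\overline\phi=\overline{\phi_{-\theta}}$. Define
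\begin{equation*}
\begin{split}
\|v\|_A^2&=\sup_y\int_{I\times\R^d}|A(t,x+y)|\,|v(t,x)|^2\,dxdt,\\
\|z\|_S^2&=\|z\|_E^2+\sum_\theta\big(\|z_\theta\|_X^2+\eta^{-1}2^k\|z_\theta\|_A^2\big).
\end{split}
\end{equation*}
The norm $S$ controls the norm of $X\cap E$. It is finite on $\CC$, since $A$ is bounded. By \eqref{Kdef} and \eqref{hyp},
\begin{equation}\label{AN}
\eta^{-1}2^k\|v\|_A^2\leq2\NN(v)^2\qquad\text{if }v\in\WW_{2^k\omega},\ \omega\in\Omega.
\end{equation}
Put $\mathcal D_1^2=\mathcal D^2+\eta\|\phi\|_S^2$. Our first goal is the estimate $\|\phi\|_S\lesssim\mathcal D_1$.

\textbf{Step 1:} paraproducts. Let $F=L\phi$ and $F_\theta^A=A_{(k)}\cdot\nabla\phi_\theta$. We show that
\begin{equation}\label{para}
P_\theta F=F^A_\theta+B_{(k)}\cdot\nabla\psi_\theta+G^0_\theta,\qquad\sum_\theta\|G^0_\theta\|_{L^{p'}}^2\lesssim\mathcal D_1^2.
\end{equation}
Write
\begin{equation*}
A\cdot\nabla\phi=\sum_lA_{(l)}\cdot\nabla P_l\phi+\sum_jP_jA\cdot\nabla P_{\leq j+k_0-1}\phi.
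\end{equation*}
The second sum is bounded in $L^{p'}$ by
\begin{equation*}
\Big\|\Big(\sum_j4^j|P_jA|^2\Big)^{1/2}\Big\|_{L^q}\Big(\sum_j4^{-j}\|\nabla P_{\leq j+k_0-1}\phi\|_{L^p}^2\Big)^{1/2}\lesssim\eta\|\phi\|_S.
\end{equation*}
Since $p'\leq2$, we have $\sum_\theta\|P_\theta G\|_{L^{p'}}^2\lesssim\|G\|_{L^{p'}}^2$ for every $G$. So the contributions of this sum and of $f$ can be included in $G^0_\theta$. Next, apply $P_\theta$ to the first sum and subtract $F_\theta^A$. The result is
\begin{equation*}
\sum_{|l-k|\leq5}\Big([P_\theta,A_{(l)}]\cdot\nabla P_l\phi+(A_{(l)}-A_{(k)})\cdot\nabla P_l\phi_\theta\Big).
\end{equation*}
Its $L^{p'}$ norm is at most $C\|\nabla A\|_{L^q}\sum_{|l-k|\leq5}\|P_l\phi\|_{L^p}$. The term $B\cdot\nabla\overline\phi$ is treated in the same way. This proves \eqref{para}.

Since $|A_{(k)}|\lesssim\Lambda_{2^k}A$ and $|\nabla\phi_\theta|\lesssim2^k\Lambda_{2^k}\phi_\theta$, we also have
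\begin{equation}\label{FA}
\big\||F^A_\theta|\,|v|\big\|_{L^1}\lesssim2^k\|\phi_\theta\|_A\|v\|_A.
\end{equation}

\textbf{Step 2:} removal of $B$. Let $\widetilde\varphi\in C_0^\infty(\R^d\setminus\{0\})$ be equal to $1$ on the support of $\varphi$. For $k\leq0$ let $\TT_k=0$. For $k\geq1$ let $\TT_k$ be the pseudodifferential operator with symbol
\begin{equation*}
\TT_k(t,x,\xi)=\widetilde\varphi(2^{-k}\xi)\,P_{\leq k-k_0}\Big[\frac{i\xi_jB^j(t,\cdot)}{2g^{ab}(\cdot)\xi_a\xi_b}\Big](x).
\end{equation*}
Define $w_\theta=\phi_\theta+\TT_k\psi_\theta$. By the choice of $k_0$, $w_\theta\in\WW_{2^k\omega}$. We show that
\begin{equation}\label{weq}
Lw_\theta=[P_\theta,\HH]\phi+F^A_\theta+G_\theta+G'_\theta,
\end{equation}
where $G_\theta$ has frequencies $\approx2^k$ and
\begin{equation}\label{G}
\Big(\sum_\theta\|G_\theta\|_{L^{p'}}^2\Big)^{1/2}+\sum_\theta\|G'_\theta\|_{L^{p'}}\lesssim\mathcal D_1.
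\end{equation}
For $k\leq0$ this follows from \eqref{para}, since $\|B_{(k)}\cdot\nabla\psi_\theta\|_{L^{p'}}\lesssim\eta\|\psi_\theta\|_{L^p}$. Assume $k\geq1$.

For a symbol $a$ supported in $|\xi|\approx2^k$, write $a=O(W)$ if $|\partial_\xi^\beta a|\lesssim_\beta2^{-k|\beta|}W(t,x)$ for all $\beta$. The kernel of such an operator is bounded by $C_nW(t,x)2^{kd}\langle2^k(x-y)\rangle^{-n}$ for every $n$. We have $\TT_k=O(2^{-k}\Lambda_{2^k}B)$. Using the bounds for $B$ in $L^\infty_tL^d_x$, $L^r$, and $L^q$, we get
\begin{equation}\label{Tb}
|\TT_kv|\lesssim\eta\Lambda_{2^k}v,\qquad\|\TT_kv\|_{L^{p'}}\lesssim\eta2^{-k}\min(\|v\|_{L^2},\|v\|_{L^p}).
\end{equation}
Write $\partial_tB=B'+\operatorname{div}B''$ with $B',B''$ of size $O(\eta)$ in $L^q$. Let $W=\Lambda_{2^k}(|B|+|\nabla B|+|B'|+|B''|)$, so that $\|W\|_{L^q}\lesssim\eta$. Directly from the definition,
\begin{equation}\label{symb}
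\begin{split}
&2^k\TT_k,\quad2^k\nabla_x\TT_k,\quad\nabla_x^2\TT_k,\quad\partial_t\TT_k\quad\text{are all }O(W),\\
&2g^{ab}(x)\xi_a\xi_b\TT_k-i\xi_jB^j_{(k)}\widetilde\varphi(2^{-k}\xi)=O(W).
\end{split}
\end{equation}
The last bound uses the Lipschitz continuity of $g$.

Conjugating the equation gives $i\partial_t\psi_\theta=-P_\theta\HH\overline\phi-\overline{P_{-\theta}F}$. Thus
\begin{equation}\label{LT}
L(\TT_k\psi_\theta)=i(\partial_t\TT_k)\psi_\theta-\TT_k\overline{P_{-\theta}F}-\HH\TT_k\psi_\theta-\TT_kP_\theta\HH\overline\phi.
\end{equation}
The first two terms can be included in $G_\theta$, by \eqref{symb}, \eqref{Tb}, and \eqref{para}. Here we use
\begin{equation*}
\|F^A_\theta\|_{L^2}+\|B_{(k)}\cdot\nabla\psi_\theta\|_{L^2}\lesssim\eta2^k(\|\phi_\theta\|_{L^p}+\|\phi_{-\theta}\|_{L^p}).
\end{equation*}

Let $b_k=\sum_{|l-k|\leq5}\|P_l\phi\|_{L^p}+2^{-k}\|\phi\|_{L^p}$, so that $\sum_{k\geq1}b_k^2\lesssim\|\phi\|_S^2$. By \eqref{symb}, the symbol of $\HH\TT_k$ is $g^{ab}\xi_a\xi_b\TT_k+O(W)$. Hence
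\begin{equation}\label{half1}
\|\HH\TT_k\psi_\theta-\tfrac12B_{(k)}\cdot\nabla\psi_\theta\|_{L^{p'}}\lesssim\eta b_k.
\end{equation}
The coefficients of $\HH$ are bounded with all their derivatives, so
\begin{equation*}
\|P_\theta\HH\overline\phi+g^{ab}\partial_a\partial_b\psi_\theta\|_{L^p}\lesssim2^kb_k.
\end{equation*}
In the integral which defines $\TT_k(g^{ab}\partial_a\partial_b\psi_\theta)(x)$ we replace $g^{ab}(y)$ by $g^{ab}(x)$. The error is at most $CW\Lambda_{2^k}\psi_\theta$. Using \eqref{Tb} and \eqref{symb} again,
\begin{equation}\label{half2}
\|\TT_kP_\theta\HH\overline\phi-\tfrac12B_{(k)}\cdot\nabla\psi_\theta\|_{L^{p'}}\lesssim\eta b_k.
\end{equation}
By \eqref{half1} and \eqref{half2}, the last two terms of \eqref{LT} cancel the term $B_{(k)}\cdot\nabla\psi_\theta$ in \eqref{para}, up to square summable errors.

Among these terms, only $\HH\TT_k\psi_\theta$ is not localized at frequencies $\approx2^k$. We let $G'_\theta$ be its contribution from the frequencies above $2^{k-k_0}$ in the coefficients of $\HH$. These parts of the coefficients are $O(2^{-3k})$ in $C^1$. So \eqref{Tb} gives $\|G'_\theta\|_{L^{p'}}\lesssim2^{-k}\eta\|\phi\|_{L^p}$. This completes the proof of \eqref{weq} and \eqref{G}.

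We record one more consequence of \eqref{Tb}. Let $[\,\cdot\,]$ be a seminorm which is finite on $X$, monotone in the modulus, invariant under spatial translations, and satisfies Minkowski's integral inequality. Then $[w_\theta-\phi_\theta]\lesssim\eta[\phi_{-\theta}]$. For small $\eta$ it follows that
\begin{equation}\label{equiv}
[\phi_\theta]+[\phi_{-\theta}]\approx[w_\theta]+[w_{-\theta}].
\end{equation}
This applies to $\|\cdot\|_X$ and $\|\cdot\|_A$.

\textbf{Step 3:} duality. Suppose $z\in\CC$, $z(T)=0$, and $\|Lz\|_Y\leq1$. By Lemma \ref{free}, $\|z\|_E\lesssim1$. Since $Lz_\theta=P_\theta Lz+[P_\theta,\HH]z$, Lemma \ref{free}, Lemma \ref{comm}, and \eqref{Y1} give $\sum_\theta\|z_\theta\|_{X\cap E}^2\lesssim1$. Then \eqref{Y2} and Lemma \ref{comm} give $\sum_\theta\NN(z_\theta)^2\lesssim1$. In view of \eqref{AN}, $\|z\|_S\lesssim1$.

The norm of $X\cap E$ is equivalent to the supremum of the pairings with functions in $\CC$ of $Y$ norm at most one. Each such function has the form $Lz$, with $z$ as above. Integration by parts therefore gives, for every $w\in\CC$,
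\begin{equation}\label{dual}
\|w\|_{X\cap E}\lesssim\|w(0)\|_{L^2}+\|Lw\|_{S^\ast},\qquad\|G\|_{S^\ast}:=\sup_{z\in\CC,\ \|z\|_S\leq1}|\langle G,z\rangle|.
\end{equation}
Note that $\|G\|_{S^\ast}\lesssim\|G\|_Y$.

\textbf{Step 4:} proof of \eqref{key1}. Let $R_\theta=F^A_\theta+G_\theta+G'_\theta$. The functions $F^A_\theta$ and $G_\theta$ pair only with those $z_{\theta'}$ for which $|k'-k|\leq C$. So \eqref{FA} and \eqref{G} imply
\begin{equation}\label{R}
\Big\|\sum_\theta R_\theta\Big\|_{S^\ast}^2+\sum_\theta\|R_\theta\|_{S^\ast}^2\lesssim\mathcal D_1^2.
\end{equation}
The commutators in \eqref{weq} are not small, but their sum over $\theta$ is zero. Thus $w=\sum_\theta w_\theta\in\CC$ satisfies $Lw=\sum_\theta R_\theta$. By \eqref{Tb} and orthogonality, $\|w(0)\|_{L^2}^2\lesssim\sum_\theta\|w_\theta(0)\|_{L^2}^2\lesssim\mathcal D^2$. Hence \eqref{dual} and \eqref{R} give $\|w\|_E\lesssim\mathcal D_1$.

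The difference $w-\phi$ involves only $k\geq1$, and $\jx^{-1}\leq m$. So \eqref{Tb} gives $\|w-\phi\|_E\lesssim\eta\|\phi\|_E$, and therefore
\begin{equation}\label{Ebound}
\|\phi\|_E\lesssim\mathcal D_1.
\end{equation}

Now Lemma \ref{comm} controls the commutators. Applying \eqref{dual} to each $w_\theta$, we get $\sum_\theta\|w_\theta\|_{X\cap E}^2\lesssim\mathcal D_1^2$. By \eqref{FA} and \eqref{equiv}, $\sum_\theta\||F^A_\theta|\,|w_\theta|\|_{L^1}\lesssim\eta\|\phi\|_S^2$. Together with Lemma \ref{comm} and \eqref{G}, this yields
\begin{equation}\label{Nw}
\sum_\theta\NN(w_\theta)^2\lesssim\mathcal D_1^2.
\end{equation}
From \eqref{AN}, \eqref{equiv}, \eqref{Ebound}, and \eqref{Nw} we conclude that
\begin{equation*}
\|\phi\|_S^2\lesssim\mathcal D^2+\eta\|\phi\|_S^2.
\end{equation*}
If $\eta_0$ is small, then $\|\phi\|_S\lesssim\mathcal D$. This proves \eqref{key1}, and \eqref{Nw} now holds with $\mathcal D$ in place of $\mathcal D_1$.

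\textbf{Step 5:} proof of \eqref{key2}. Fix $v\in\WW_\xi$ with $\NN(v)\leq1$, let $\lambda=|\xi|$, and define
\begin{equation*}
[G]^2=\sup_y\lambda\int_{I\times\R^d}(\chi_\mu\ast|G|^2)(t,x+y)\,|v(t,x)|^2\,dxdt.
\end{equation*}
We have to estimate $[\phi]^2$. Let $k_1$ be the largest integer with $2^{k_1+2}\leq\kappa\lambda$. By Lemma \ref{bil} (a),
\begin{equation}\label{high}
[\phi-P_{\leq k_1}\phi]^2\lesssim\lambda\mu^{d-2}\|\phi-P_{\leq k_1}\phi\|_X^2\lesssim\mu^{d-2}\|\phi\|_X\|\nabla\phi\|_X.
\end{equation}
For $k\leq k_1$ we apply Lemma \ref{bil} (b) to $w_\theta$. We may use either the scale $\mu$ or the scale $2^k$, since $|w_\theta|^2\lesssim\Lambda_{2^k}(|w_\theta|^2)$. By \eqref{equiv} and \eqref{Nw},
\begin{equation*}
[P_k\phi]\lesssim\min(\mu,2^k)^{(d-1)/2}a_k,\qquad\sum_ka_k^2\lesssim\mathcal D^2.
\end{equation*}
The terms with $2^k\leq4\mu$ can be summed by the triangle inequality. If $2^k,2^l>4\mu$ and $|k-l|\geq3$, then $\chi_\mu\ast(P_k\phi\cdot\overline{P_l\phi})=0$, by the support of $\widehat\chi$. Thus the remaining terms, with $4\mu<2^k\leq2^{k_1}$, satisfy
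\begin{equation*}
\chi_\mu\ast\Big|\sum_kP_k\phi\Big|^2\leq5\sum_k\chi_\mu\ast|P_k\phi|^2.
\end{equation*}
It follows that $[P_{\leq k_1}\phi]^2\lesssim\mu^{d-1}\mathcal D^2$. With \eqref{high} and \eqref{key1}, this proves \eqref{key2}.
\end{proof}

\end{document}
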